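\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sT}{\mathsf T}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\sI}{\mathsf I}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tent}{tent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title{Volume-Preserving Maps between the Cube, the Ball and the Sphere: Dimension-Free Lipschitz Constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

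\begin{abstract}
Volume-preserving maps from the cube are a standard way to parametrize balls and spheres. The known maps from the $n$-dimensional cube onto the ball are homeomorphisms, which forces their Lipschitz constants to grow at least like $\sqrt n$. We show that this growth disappears when the map may fold. The cube, the flat torus, the Euclidean ball and the round sphere of dimension $n$ and volume one are measure-preserving Lipschitz images of one another, with a constant independent of $n$. The maps are exact and use no additional dimensions. The main tool is a random polynomial map that sends every orbit in a large family of finite group orbits to a measure that is nearly Gaussian on all unit boxes. As a consequence, a map with universal Lipschitz constant turns $n$ independent uniform variables into $n$ independent Gaussian variables up to total variation $e^{-n}$.
\end{abstract}

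\section{Introduction}

Measure-preserving parametrizations by the cube are used to construct grids and well-distributed point sets on balls and spheres \citep[see][]{beltran}. Their quality is governed by the Lipschitz constant, which bounds the diameters of grid cells and the loss in any concentration, isoperimetric or spectral inequality that the map transports. The existence of a measure-preserving Lipschitz map is also the basic order relation between metric measure spaces \citep[Chapter~$3\frac12$]{gromov}.

The cube, the ball and the sphere of volume one look alike by the usual tests. Each has diameter of order $\sqrt n$, and each is an image of the standard Gaussian measure under a map with universal Lipschitz constant. The problem we address is whether they are such images \emph{of one another}.

There are two obstacles, one topological and one analytic. Every point of the cube is within distance $1/2$ of its boundary, whereas the ball has inradius of order $\sqrt n$. A map with bounded Lipschitz constant therefore cannot be a homeomorphism. A map that folds, however, produces a density with jumps, and even a density that is uniformly close to a constant cannot in general be corrected by a bi-Lipschitz map \citep{burago,mcmullen}.

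The discrete counterpart of the problem, for the Boolean cube and the Hamming ball, was raised by \citet{lovett} and solved by \citet{bcs}. \citet[Problem~4.1]{kolesnikov} asks for Lipschitz bounds on transport from product measures to convex bodies, but his problem concerns the optimal map, which we do not study. We know of no printed statement of the continuous problem in exactly our form, and of no dimension-free bound in either direction between the cube and the ball.

\subsection{Results and Contributions}

We solve the problem affirmatively (Theorem~\ref{thm:main}). The maps between the cube and the torus, and from the sphere to the ball, are elementary. The work lies in the two remaining directions.

To pass from the cube to the sphere, we split the coordinates into two blocks. We translate one block by a Lipschitz function of the other, and then apply a many-to-one map to the other block. The first block is thereby averaged over exponentially many translations. Theorem~\ref{thm:orbit} shows that these translations can be made to imitate a Gaussian vector, uniformly over all fibers. Two rounds give a nearly Gaussian density, which we fold onto a hemisphere. One reserved coordinate removes the jumps, and the heat flow removes the remaining error.

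To pass from the ball to the cube, we write the ball as a sphere times a short interval, spread the sphere into a nearly Gaussian measure, and wrap that measure around a torus.

The paper thus makes three contributions.
\begin{itemize}
\item[(1)] We construct exact measure-preserving maps with universal Lipschitz constant between any two of the four spaces, in every dimension.
\item[(2)] We prove a local Gaussian approximation for random polynomial maps whose target dimension is proportional to the source dimension.
\item[(3)] We deduce a version of Caffarelli's contraction theorem with the cube as source and an exponentially small error, which cannot be avoided.
\end{itemize}

\subsection{Related Work}

\noindent\textbf{Maps between the cube and the ball.}
\citet{fonseca} and \citet{ghkr} construct volume-preserving bi-Lipschitz homeomorphisms in each fixed dimension. \citet{beltran} give measure-preserving diffeomorphisms from the open cube onto the open ball and onto full-measure subsets of spheres and projective spaces. \citet{cheng} study Lipschitz constants of homeomorphisms from the $\ell_\infty^n$ ball onto the $\ell_2^n$ ball, with no volume constraint. We give up injectivity and obtain constants that no homeomorphism from the cube onto the ball can attain.

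\noindent\textbf{Lipschitz transport and prescribed Jacobians.}
Dimension-free maps are known from the Gaussian measure onto uniformly log-concave measures \citep{caffarelli} and onto $\ell_p$ balls with $p\ge2$ \citep{latala}. Our correction step uses the flow method of \citet{moser} in the heat-flow form of \citet{kim}. Closely related estimates are due to \citet{riviere} for densities with a modulus of continuity and to \citet{fathi} for log-Lipschitz densities. We also use the triangular rearrangement of \citet{rosenblatt} and \citet{knothe}. The Gaussian tail is folded by a radial form of the interior-displaced projection of \citet{koo}.

\noindent\textbf{Gaussian approximation by random maps.}
\citet{eldan} prove pointwise Gaussian estimates for random linear marginals of dimension $n^c$, and \citet{mikulincer} proves central limit theorems for tensor powers. Our estimate holds in proportional dimension, for discrete measures, and simultaneously over a continuum of them. The two-block translation scheme is familiar from Feistel networks and additive coupling layers \citep{dinh}.

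\section{The Model Spaces: Transport and Its Obstacles}\label{sec:setting}

Let $\sQ^n=[0,1]^n$ and $\sT^n=\R^n/\Z^n$. Let $\sB^n\subset\R^n$ and $\sS^n\subset\R^{n+1}$ be the ball and the sphere of radius $\sqrt n$, and let $\sS^n_+=\sS^n\cap\{x_0\ge0\}$. Each space carries its Euclidean or geodesic distance and its normalized volume. Rescaling to volume one changes distances by factors bounded above and below independently of $n$. Products carry the product measure and the $\ell_2$ product metric.

A map $X\to Y$ is \emph{measure-preserving} if it pushes the measure of $X$ forward to that of $Y$. For spaces indexed by the dimension, we write $X\succeq Y$ if there is such a map whose Lipschitz constant is bounded by a universal constant.

Three relations are elementary:
\begin{equation}\label{eq:elementary}
\sQ^n\succeq\sT^n\succeq\sQ^n,\qquad \sS^n\succeq\sS^n_+\succeq\sS^n,\qquad \sS^n_+\succeq\sB^n .
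\end{equation}
The first uses the quotient map and the function $\tent(x)=2\dist(x,\Z)$ in each coordinate. The second uses $x_0\mapsto|x_0|$ and the doubling of the polar angle in the $(x_0,x_1)$ half-plane. The third uses the radial rearrangement (Section~\ref{pf:main}).

\begin{Theorem}[Equivalence of the model spaces]\label{thm:main}
There is a universal constant $C$ such that, for every $n\ge1$ and all $X,Y\in\{\sQ^n,\sT^n,\sB^n,\sS^n\}$, there is a $C$-Lipschitz measure-preserving map from $X$ onto $Y$.
\end{Theorem}

Injectivity cannot be added. A homeomorphism $\sQ^n\to\sB^n$ sends boundary to boundary, and the preimage of the center lies within $1/2$ of $\partial\sQ^n$. Its Lipschitz constant is therefore at least $2\sqrt n$.

\section{Equidistribution and Exact Correction}

This section states the tools behind Theorem~\ref{thm:main}. The first produces an approximately correct density, and the others make it exact.

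\subsection{Random polynomial maps}

We write $\gamma$ for the standard Gaussian measure and for its density, in any dimension. A \emph{box} is a product of closed intervals of length at most $2$. Let $\mathcal Y_d$ be the set of $y\in\C^d$ such that $|y_i|\le1$ for all $i$, with equality for at least $7d/8$ indices. For an integer $K\ge2$, let $\omega$ be a vector of independent uniform $K$th roots of unity, acting on $y$ coordinatewise.

\begin{Theorem}[Gaussian equidistribution of orbits]\label{thm:orbit}
For every $H\ge1$ and every integer $K\ge K_0(H)$ there are $L$ and $n_0$ with the following property. If $n\ge n_0$, $n/5\le d\le n$ and $1\le m\le n$, then there is an $L$-Lipschitz map $g:\C^d\to\R^m$ with $|g|\le10\sqrt{Hn}$ such that
\begin{equation}\label{eq:orbit}
\bigl|\prob_\omega\{g(\omega y)\in E\}-\gamma(E)\bigr|\le n^{-2}\gamma(E)+e^{-Hn}
\end{equation}
for every $y\in\mathcal Y_d$ and every box $E\subset\R^m$.
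\end{Theorem}

A unit box has exponentially small Gaussian measure. It is therefore essential that the first error is relative and that $H$ is arbitrary.

\subsection{From approximate to exact}

Below, $M$ is one of $\sT^m$, $\sS^m$ and $\sS^m_+$ with $m\ge2$, and densities on $M$ refer to normalized volume.

\begin{Proposition}[Correction of a Lipschitz density]\label{prop:heat}
Let $A\ge1$ and let $\rho$ be a probability density on $M$. Suppose that either
\begin{itemize}
\item[(a)] $|\rho-1|\le1/m$ and $\rho$ is $e^{Am}$-Lipschitz, or
\item[(b)] $M\ne\sT^m$, $1/A\le\rho\le A$, and $\rho$ is $A$-Lipschitz.
\end{itemize}
Then some map $M\to M$, whose Lipschitz constant is bounded in terms of $A$ alone, pushes $\rho$ to the uniform measure.
\end{Proposition}

Our densities have jumps, so Proposition~\ref{prop:heat} does not apply to them directly. We make the jumps move with one further coordinate $s$, so that integration in $s$ smooths them. The next lemma then restores independence between $s$ and the other coordinates.

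\begin{Lemma}[Rearrangement in one coordinate]\label{lem:fiber}
Let $(\zeta,s)$ have density $\rho_s(\zeta)\in[1/2,2]$ on $M\times[0,1]$. Suppose $R(\zeta,s)=\int_0^s\rho_{s'}(\zeta)\,ds'$ has a version that is $\Lambda$-Lipschitz in $\zeta$ for every $s$. Then $U=R(\zeta,s)/R(\zeta,1)$ is uniform on $[0,1]$ and independent of $\zeta$, whose density is $R(\cdot,1)$. The function $U$ is $4\Lambda$-Lipschitz in $\zeta$, is $4$-Lipschitz in $s$, and equals $s$ when $s\in\{0,1\}$.
\end{Lemma}

\begin{proof}
The function $U(\zeta,\cdot)$ is the conditional distribution function of $s$. The bounds follow from the quotient rule and $R(\zeta,1)\ge1/2$.
\end{proof}

\section{Construction of the Maps}

\subsection{From the cube to the sphere}

Let $\sI_n$ be the interval $[0,\frac65\sqrt n]$ with probability density proportional to $\cos^{n-1}(t/\sqrt n)$. It represents a truncated latitude on $\sS^n$.

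\begin{Proposition}\label{prop:up}
For all sufficiently large $n$,
\[
\text{(i) }\ \sT^{n-1}\times[0,1]\succeq\sT^{n-1}\times\sI_n,\qquad
\text{(ii) }\ \sT^{n-1}\times\sI_n\succeq\sS^{n-1}_+\times\sI_n,\qquad
\text{(iii) }\ \sS^{n-1}_+\times\sI_n\succeq\sS^n_+ .
\]
\end{Proposition}

Part (ii) is the main step. The latitude is created beforehand because it supplies the coordinate $s$ of Lemma~\ref{lem:fiber}.

\subsection{From the ball to the cube}

\begin{Proposition}\label{prop:down}
There is a universal integer $k\ge2$ such that, for all sufficiently large $n$ and $m=n-1$,
\[
\text{(i) }\ \sB^n\succeq\sS^m\times[0,\tfrac1n],\qquad
\text{(ii) }\ \sS^m\times[0,\tfrac1n]\succeq\sT^m\times[0,k^{-m}],\qquad
\text{(iii) }\ \sQ^m\times[0,k^{-m}]\succeq\sT^n,
\]
where the intervals carry the uniform measure.
\end{Proposition}

Here Lemma~\ref{lem:fiber} is applied with an exponentially large $\Lambda$. We compensate by shrinking the last coordinate, and part (iii) restores its length at constant cost.

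\subsection{Consequences}

A product of $C$-Lipschitz maps is $C$-Lipschitz. Passing through the cube therefore extends Theorem~\ref{thm:main} to any two products of model spaces with the same total dimension. The constant does not depend on the number of factors. The following corollary treats unbounded targets.

\begin{Corollary}[Contraction from the cube]\label{cor:gauss}
For every $A\ge1$ there is $L_A$ with the following property. If $\mu=e^{-W}dx$ is a probability measure on $\R^n$ with $\nabla^2W\ge{\rm Id}$, then some $L_A$-Lipschitz map $\sQ^n\to\R^n$ pushes the uniform measure to within total variation $e^{-An}$ of $\mu$. For $\mu=\gamma$, every $L$-Lipschitz map has error at least $ce^{-L^2n}$, with $c>0$ universal.
\end{Corollary}

\section{Conclusion and Discussion}

The cube, the torus, the ball and the sphere are equivalent under measure-preserving Lipschitz maps, up to one universal factor. Any quantity that is monotone under such maps therefore agrees on the four spaces up to a universal change of scale.

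Two questions remain. Our constant is very large and the map from the cube involves a random choice, so an explicit map with a moderate constant would be of interest. We also do not know whether every convex body of volume one can be mapped onto the ball of volume one, preserving measure, with a universal Lipschitz constant.

\clearpage
\appendix
\begin{center}{\Large\bf Supplementary Material}\end{center}

The supplement has two parts.
\begin{itemize}
\item Section~\ref{app:tools} fixes conventions and states the known results that we use.
\item Section~\ref{app:proofs} contains the proofs.
\end{itemize}

\section{Conventions and Standard Results}\label{app:tools}

The letters $C,c$ denote positive universal constants that may change from line to line. A subscript indicates dependence on a parameter. The dimension is taken large after all constants have been chosen. We write $a=b\pm e$ for $|a-b|\le e$, and $\one=(1,\dots,1)$. All source spaces are geodesic, so Lipschitz bounds for continuous maps can be checked locally and piece by piece.

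\paragraph{Contraction theorem \citep{caffarelli,kolesnikov}.}
Let $e^{-V}$ be a probability density on $\R^m$ with $\nabla^2V\le a\,{\rm Id}$. Let $e^{-W}$ be one on a convex set with $\nabla^2W\ge b\,{\rm Id}$, $b>0$. The optimal transport map from the first to the second is $\sqrt{a/b}$-Lipschitz. On the line this map is the increasing rearrangement, and for radial measures it is the increasing radial rearrangement.

The \emph{profile} of a density on the line is its value at the $u$-quantile, as a function of $u$. The profile of a log-concave density is concave.

\paragraph{Heat semigroup \citep{bgl}.}
On a closed manifold with Ricci curvature at least $\kappa\ge0$, the semigroup $P_t=e^{t\Delta}$ satisfies
\begin{equation}\label{eq:BE}
\|\nabla P_tf\|_\infty\le e^{-\kappa t}\|\nabla f\|_\infty,\qquad \|\nabla P_tf\|_\infty\le\|f\|_\infty/\sqrt{2t}.
\end{equation}

\paragraph{Hermite polynomials \citep{janson}.}
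The orthonormal Hermite polynomials $h_\alpha$ on $\R^m$ satisfy, for $0<r<1$,
\begin{equation}\label{eq:hermite}
e^{i\xi\cdot x}=e^{-|\xi|^2/2}\sum_\alpha\frac{(i\xi)^\alpha}{\sqrt{\alpha!}}h_\alpha(x),\qquad
\sum_\alpha r^{|\alpha|}h_\alpha(x)^2=(1-r^2)^{-m/2}e^{r|x|^2/(1+r)}.
\end{equation}
If $G$ is a centered Gaussian vector with covariance $s^2{\rm Id}$, the Wick product $W_\alpha(G)=s^{|\alpha|}h_\alpha(G/s)$ is a polynomial in $G$ and $s^2$ and lies in the Wiener chaos of order $|\alpha|$. If two such vectors are jointly Gaussian with cross-covariance $\varrho\,{\rm Id}$, then $\E W_\alpha(G)W_\alpha(G')=\varrho^{|\alpha|}$. Every $T$ in the chaos of order $j$ satisfies $\|T\|_{2p}^2\le(2p)^j\|T\|_2^2$ for $p\ge1$.

\section{Proofs}\label{app:proofs}

\subsection{Proof of Theorem~\ref{thm:orbit}}

We need the following Nikolskii-type inequality, proved in Section~\ref{pf:poly}.

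\begin{Lemma}\label{lem:poly}
Let $F$ be a nonnegative polynomial of degree at most $\Delta$ on a convex body in $\R^\ell$, $\ell\ge2$. Then $\max F\le\{C(1+\Delta/\ell)\}^{3\ell}\avg F$.
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
Put $r_H=10\sqrt H$. We choose constants $H_1$, $B$, $D$, $K$ in this order, each large in terms of $H$ and the preceding ones. Both $D$ and $K$ are integers.

\medskip\noindent\textbf{Step 1: the random map.}
Let $N=\lfloor d/2\rfloor$, so that $n/11\le N\le n/2$. Let $A_1,\dots,A_m$ be $(D+1)$-linear forms on $\C^N$ whose coefficients have independent standard normal real and imaginary parts. For $\theta=(u,v)\in\C^N\times\C^N$, set
\[
G(\theta)=\bigl(\re A_k(u,v,\dots,v)\bigr)_{k\le m}.
\]
Its coordinates are independent Gaussian fields with covariance $\re(\langle u,u'\rangle\langle v,v'\rangle^D)$.

The real multilinear form $\sum_kw_k\re A_k(u,v_1,\dots,v_D)$ is standard normal at each tuple of unit vectors. Its norm is at most twice its maximum modulus on a product of $1/(2D+4)$-nets, which has $e^{C_Dn}$ points. Hence, with probability tending to one,
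\begin{equation}\label{eq:GLip}
G\text{ is }C_D\sqrt n\text{-Lipschitz on }\{|u|,|v|\le1\}.
\end{equation}

Let $\mathcal K\subset\R^{4N}$ be the convex body defined by $|u|,|v|\le1$ and $|u_i|^2,|v_i|^2\le2/N$ for all $i$. Let $\mathcal G\subset\mathcal K$ be the subset where $|u|=|v|=1$. Write $\sigma_\theta$ for the law of $G(\omega\theta)$ under $\omega$, with the forms held fixed.

If $(u,v)\in\mathcal K$ and $|v|^2\ge3/4$, then at least $N/4$ coordinates of $v$ have modulus at least $1/(2\sqrt N)$. We call these coordinates large. The same holds for $u$. For such $v$, every $x\in\C^N$ and every $\delta\ge1/K$,
\begin{equation}\label{eq:smallball}
\prob_\omega\{|\omega v-x|\le\delta\}\le(C\delta)^{N/8}.
\end{equation}
Indeed, on this event at least $N/8$ large coordinates satisfy $|\omega_iv_i-x_i|\le3\delta/\sqrt N$. Each does so independently with probability at most $C\delta$, and there are at most $2^N$ sets of indices.

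\medskip\noindent\textbf{Step 2: Hermite coefficients.}
For $\theta\in\mathcal K$ let $T_\alpha(\theta)=\E_\omega W_\alpha(G(\omega\theta))$. This is a polynomial of degree at most $(D+1)|\alpha|$ in the real coordinates of $\theta$. On $\mathcal G$ it equals $\int h_\alpha\,d\sigma_\theta$. Put
\[
t_j^2=\max_{\theta\in\mathcal K}\sum_{|\alpha|=j}T_\alpha(\theta)^2,\qquad q=|\langle\omega v,v\rangle|,\qquad \kappa_j=\max_{\theta\in\mathcal K}\E_\omega q^{Dj}.
\]
The covariance formula gives $\E T_\alpha^2\le\kappa_{|\alpha|}$, and there are at most $\{e(1+n/j)\}^j$ indices of order $j$. Apply Lemma~\ref{lem:poly} to $(\sum_{|\alpha|=j}T_\alpha^2)^p$, take expectations, and use Minkowski's inequality and hypercontractivity. For every integer $p\ge1$ this gives
\begin{equation}\label{eq:tj}
\E t_j^2\le\|t_j^2\|_p\le\{C(1+pDj/n)\}^{6n/p}\,(2p)^j\,\{e(1+n/j)\}^j\,\kappa_j .
\end{equation}
Let $J=\lfloor n/\sqrt D\rfloor$. We treat two ranges of $j$.

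Suppose $1\le j\le J$, and put $\lambda=n/j\ge\sqrt D$. We have $q=|\sum_i|v_i|^2\omega_i|\le1$ and $\sum_i|v_i|^4\le2/N$. For $D\ge60$, Hoeffding's inequality gives $\kappa_j\le\max_\theta\E_\omega q^{60j}\le(C/\lambda)^{30j}$. With $p=\lceil\lambda\rceil$, the first factor in \eqref{eq:tj} is at most $(CD)^{6j}\le(C\lambda^2)^{6j}$. Hence $\E t_j^2\le(C\lambda^{-16})^j$, and $\prob(t_j>\lambda^{-7j})\le(C/D)^j$.

Suppose $j>J$, and put $\delta=D^{-1/8}$. If $q\ge1-\delta^2$, then $|v|^2\ge3/4$ and $|\omega v-zv|\le\sqrt2\,\delta$ for some unimodular $z$. By \eqref{eq:smallball} and a $\delta$-net of the circle, this event has probability at most $(C\delta)^{N/16}$. Since $Dj\ge\sqrt D\,n$,
\[
\kappa_j\le e^{-D^{1/4}n}+(C\delta)^{N/16}\le C^nD^{-c_0n}
\]
for a universal $c_0>0$. Taking $p=\lceil12/c_0\rceil$ in \eqref{eq:tj} gives $\E t_j^2\le C^{n+j}D^{-c_0n/2}$.

By Markov's inequality and a union bound, with probability at least $3/4$,
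\begin{equation}\label{eq:tbounds}
t_j\le(j/n)^{7j}\quad(1\le j\le J),\qquad t_j\le C^{n+j}D^{-cn}\quad(j>J).
\end{equation}

\medskip\noindent\textbf{Step 3: high frequencies.}
We show that, with probability tending to one,
\begin{equation}\label{eq:high}
|\widehat\sigma_\theta(\xi)|\le e^{-H_1n}\qquad\text{for all }\theta\in\mathcal G\text{ and }B\sqrt n\le|\xi|\le e^{H_1n},
\end{equation}
where $B$ depends only on $H_1$.

Fix $\theta=(u,v)$ and $\xi$. The fields $a_i(v)=\sum_k\xi_kA_k(e_i,v,\dots,v)$, $i\le N$, are independent. Averaging first over the roots of unity that act on $u$ gives
\begin{equation}\label{eq:product}
|\widehat\sigma_\theta(\xi)|\le\E_\omega\prod_{i\le N}\bigl|\phi(u_ia_i(\omega v))\bigr|,\qquad \phi(z)=\avg_{w^K=1}e^{i\re(wz)}.
\end{equation}
If $Z$ is Gaussian in $\C=\R^2$, with any mean and covariance $s^2{\rm Id}$, then
\begin{equation}\label{eq:phi}
\E|\phi(Z)|^2\le\avg_{w,w'}e^{-s^2|w-w'|^2/2}\le1/K+C/s .
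\end{equation}

Let $p=\lfloor N/32\rfloor$ and $\delta=B^{-1/2}$. We expand the $p$th power of \eqref{eq:product} using independent copies $v^1,\dots,v^p$ of $\omega v$. Let $d_r$ be the distance from $v^r$ to the complex span of $v^1,\dots,v^{r-1}$. The unit ball of that span has a $\delta$-net with at most $(3/\delta)^{N/16}$ points. Thus \eqref{eq:smallball} gives
\[
\prob(d_r\le\delta\mid v^1,\dots,v^{r-1})\le(C\delta)^{N/16}.
\]

Now fix $v^1,\dots,v^p$. The squared distance from $(v^r)^{\otimes D}$ to the span of the earlier tensor powers is at least $1-(1-d_r^2)^D\ge d_r^2$. Given all $a_i(v^{r'})$ with $r'<r$, the variables $a_i(v^r)$ are therefore independent Gaussians with scalar covariance at least $|\xi|^2d_r^2\,{\rm Id}$. If $d_r>\delta$, we apply \eqref{eq:phi} to the large coordinates of $u$, with $s\ge B\delta/2$. The conditional expectation of the $r$th product is then at most $(C\delta)^{N/8}$.

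Integrating successively over $r=p,\dots,1$, first in the forms and then in the vectors, we obtain $\E|\widehat\sigma_\theta(\xi)|^p\le(C\delta)^{Np/16}$. Consequently
\[
\prob\{|\widehat\sigma_\theta(\xi)|>\tfrac12e^{-H_1n}\}\le\exp\{-n^2(c\log B-CH_1)\}.
\]
On the event \eqref{eq:GLip}, the function $\widehat\sigma_\theta(\xi)$ is $3ne^{H_1n}$-Lipschitz in $(\theta,\xi)$ on the set in \eqref{eq:high}. That set has an $e^{-3H_1n}$-net with at most $e^{CH_1n^2}$ points. A union bound proves \eqref{eq:high} for large $B$.

From now on we fix forms satisfying \eqref{eq:GLip}, \eqref{eq:tbounds} and \eqref{eq:high}, and let $\theta\in\mathcal G$ be arbitrary.

\medskip\noindent\textbf{Step 4: a comparison measure.}
Let $P=\sum_{1\le|\alpha|\le J}T_\alpha(\theta)h_\alpha$ and $\mu=(1+P)\gamma$. This is a signed measure of total mass one. The Cauchy--Schwarz inequality, \eqref{eq:tbounds}, and \eqref{eq:hermite} with $r=j/n\le1/4$ give
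\[
|P(x)|\le\sum_{j=1}^J\bigl\{(j/n)^6e^{1+|x|^2/(2n)}\bigr\}^j .
\]
We may assume $\sqrt D\ge e^{1+r_H^2}$. Then $|P|\le\sum_{j\le J}(j/n)^{5j}\le n^{-4}$ when $|x|\le r_H\sqrt n$, and $|P|\le e^{|x|^2/8}$ everywhere. In particular, $|\mu|$ has Lebesgue density at most $2$, and
\begin{equation}\label{eq:mutail}
\int_{|x|>r_H\sqrt n/2}(1+|P|)\,d\gamma\le2^{1+n/2}e^{-r_H^2n/32}\le e^{-2Hn}.
\end{equation}

By \eqref{eq:hermite}, $\widehat\mu$ consists of the terms of order at most $J$ in the expansion of $\widehat\sigma_\theta$. Since $\sum_ja^j/\sqrt{j!}\le2e^{a^2}$, the bounds \eqref{eq:tbounds} give
\[
|\widehat\sigma_\theta(\xi)-\widehat\mu(\xi)|\le\sum_{j>J}t_j\frac{|\xi|^j}{\sqrt{j!}}\le C^nD^{-cn}e^{C|\xi|^2},\qquad |\widehat\mu(\xi)|\le2e^{-|\xi|^2/4}.
\]
For $|\xi|\le B\sqrt n$ we use the first bound, with $D$ large. For larger $|\xi|$ we use the second bound and \eqref{eq:high}. Thus
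\begin{equation}\label{eq:fourier}
|\widehat\sigma_\theta-\widehat\mu|\le2e^{-H_1n}\ \text{ for }|\xi|\le e^{H_1n},\qquad |\widehat\sigma_\theta-\widehat\mu|\le3\ \text{ everywhere}.
\end{equation}

\medskip\noindent\textbf{Step 5: boxes.}
For an interval $I=[a,b]$ of length at most $2$, let $\tau_k(x)=(1-2^k\dist(x,I))_+$. Define $f_0=\tau_0$ and $F_0=2\tau_0$. For $k\ge1$ define
\[
f_k=\tau_k-\tau_{k-1},\qquad F_k(x)=(1-2^{k-1}|x-a|)_++(1-2^{k-1}|x-b|)_+ .
\]
Then $\sum_kf_k=1_I$ and $\sum_{l\ge k}|f_l|\le F_k$ pointwise. Each of $f_k$ and $F_k$ has $L^1$ norm at most $C2^{-k}$, and its second derivative is a measure of mass at most $C2^k$. Its Fourier transform is therefore bounded by $C\min(2^{-k},2^k\xi^{-2})$, which has integral at most $C$.

For a box $E$ and $\mathbf k\in\Z_{\ge0}^m$, let $f_{\mathbf k}$ and $F_{\mathbf k}$ be the corresponding tensor products. Put $k_*=\lceil H_1n/2\rceil$. If $|\xi|>e^{H_1n}$, some coordinate of $\xi$ exceeds $e^{H_1n}/\sqrt n$ in modulus. Fourier inversion and \eqref{eq:fourier} thus give, for $|\mathbf k|_1\le k_*$,
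\[
\Bigl|\int f_{\mathbf k}\,d(\sigma_\theta-\mu)\Bigr|+\Bigl|\int F_{\mathbf k}\,d(\sigma_\theta-\mu)\Bigr|\le C^n2^{k_*}e^{-H_1n}.
\]
Every multi-index of order at least $k_*$ dominates one of order exactly $k_*$. Hence
\[
\Bigl|1_E-\sum_{|\mathbf k|_1<k_*}f_{\mathbf k}\Bigr|\le\sum_{|\mathbf k|_1=k_*}F_{\mathbf k}.
\]
Each term on the right has $|\mu|$-integral at most $C^n2^{-k_*}$, and its $\sigma_\theta$-integral is then controlled by the previous display. There are at most $(CH_1)^n$ multi-indices of order at most $k_*$. Therefore
\begin{equation}\label{eq:box}
|\sigma_\theta(E)-\mu(E)|\le(CH_1)^n\bigl(2^{k_*}e^{-H_1n}+2^{-k_*}\bigr)\le(CH_1)^ne^{-H_1n/3}.
\end{equation}

\medskip\noindent\textbf{Step 6: conclusion.}
Take a grid of unit cubes whose boundaries carry no $\sigma_\theta$-mass. The cubes that meet $\{|x|\le r_H\sqrt n/2\}$ lie in $\{|x|\le r_H\sqrt n\}$, and there are at most $(Cr_H)^n$ of them. Summing \eqref{eq:box} over these cubes and using \eqref{eq:mutail} gives $\sigma_\theta\{|x|>r_H\sqrt n\}\le2e^{-2Hn}$ when $H_1$ is large.

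Let $\Pi$ be the nearest-point projection onto $\{|x|\le r_H\sqrt n\}$. Let $y'$ and $y''$ be the first two blocks of $N$ coordinates of $y$, and define
\[
g(y)=\Pi\,G\Bigl(\frac{y'}{\max(|y'|,\sqrt{N/2})},\frac{y''}{\max(|y''|,\sqrt{N/2})}\Bigr).
\]
By \eqref{eq:GLip}, $g$ is $C_D$-Lipschitz. If $y\in\mathcal Y_d$, the argument of $G$ is a point $\theta\in\mathcal G$, and $g(\omega y)$ has law $\Pi_\#\sigma_\theta$. The projection changes probabilities by at most $2e^{-2Hn}$. Step 4 gives $|\mu(E)-\gamma(E)|\le n^{-4}\gamma(E)+e^{-2Hn}$. Together with \eqref{eq:box}, this proves \eqref{eq:orbit}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:heat}}

\begin{proof}
Suppose first that $M$ is $\sT^m$ or $\sS^m$. Put $\rho_t=P_t\rho$ and $b(t)=\|\nabla\rho_t\|_\infty$. Every unit-speed geodesic is an integral curve of a Killing field $X$ with $|X|\le1$, and $X$ commutes with $P_t$. Since $XX\rho_t=XP_{t/2}(X\rho_{t/2})$, the bound \eqref{eq:BE} gives $\|\nabla^2\rho_t\|_{\rm op}\le b(t/2)/\sqrt t$. Thus the vector field $-\nabla\log\rho_t$ has norm at most $C_Ab(t)$ and Lipschitz constant at most
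\[
\ell(t)=C_A\{b(t/2)/\sqrt t+b(t)^2\}.
\]

In case (b) the Ricci curvature is at least $1/2$, so $b(t)\le Ae^{-t/2}$.

In case (a) we have $b(t)\le\min\{e^{Am},1/(m\sqrt t)\}$. Hence $\int_0^2\ell\le C_Am^{-1}\log(me^{Am})\le C_A$. Moreover, $b(t)\le Ce^{-t/2}$ for $t\ge1$. On the sphere this follows from \eqref{eq:BE}. On the torus, each partial derivative of $\rho_t$ is the convolution of $\rho-1$ with a kernel of $L^1$ norm at most $Ce^{-t}$, so $b(t)\le Ce^{-t}/\sqrt m$.

In both cases $\int_0^\infty(\ell+b)\le C_A$. The flow of $-\nabla\log\rho_t$ pushes $\rho$ to $\rho_t$, by the continuity equation. By Gr\"onwall's inequality it is $C_A$-Lipschitz, and it converges uniformly as $t\to\infty$. Its limit pushes $\rho$ to the uniform measure.

For $\sS^m_+$, extend $\rho$ evenly to $\sS^m$. The vector field is then tangent to the equator, so its flow preserves the hemisphere.
\end{proof}

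\subsection{Proof of Proposition~\ref{prop:up}}

We record three preliminary facts.

First, let $\nu(x)=\gamma(x-[0,1]^\ell)$ be the density of the sum of a Gaussian vector and a uniform point of the cube, in any dimension $\ell\le n$. It is $1$-Lipschitz. In dimension one, $(-\log\nu)''$ equals one minus the variance of a law on $[0,1]$, so it lies in $[3/4,1]$. By the contraction theorem, the increasing map $\psi$ from $\nu$ to $\gamma$ satisfies $1/2\le\psi'\le1$. Since $\psi'=\nu/(\gamma\circ\psi)$, we also have $|(\log\psi')'(x)|\le C(1+|x|)$. Let $\Psi$ apply $\psi$ to each coordinate, and let $\mathcal J$ be the Jacobian of $\Psi^{-1}$. Then
\begin{equation}\label{eq:Psi}
\gamma=\mathcal J\cdot(\nu\circ\Psi^{-1}),\qquad 1\le\mathcal J\le2^n,\qquad |\nabla\log\mathcal J(x)|\le C(\sqrt n+|x|).
\end{equation}

Second, the density of $\sI_n$ lies in $[2e^{-2n},C]$, and its logarithm is $C\sqrt n$-Lipschitz.

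Third, in normal coordinates at a pole, the measure of $\sS^m$ has density $e^{-V}/\vol(\sS^m)$ on $\{|z|<\pi\sqrt m\}$, where
\begin{equation}\label{eq:V}
V(z)=-(m-1)\log\frac{\sin(|z|/\sqrt m)}{|z|/\sqrt m},\qquad \nabla^2V\ge\tfrac16{\rm Id},\qquad 1\le\vol(\sS^m)\le C^m.
\end{equation}
The Hessian bound holds because $-\log(\sin t/t)-t^2/6$ is an even power series with nonnegative coefficients.

\begin{proof}[Proof of Proposition~\ref{prop:up}]
\textbf{Part (i).}
Let $\mathcal I$ be the profile of the even extension of $\sI_n$. It is concave, symmetric about $1/2$, and at least $e^{-2n}$. The potential of this even extension has second derivative at least $1/2$. The contraction theorem therefore gives $\mathcal I(F_\nu(\xi))\ge\nu(\xi)/2$, where $F_\nu$ is the distribution function of $\nu$.

Take $g$ and $K$ from Theorem~\ref{thm:orbit} with $H=5$, $d=n-1$ and $m=1$. Map $(y,x)\in\sT^{n-1}\times[0,1]$ to
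\[
(w,\xi)=\bigl(Ky,\ x+g(e^{2\pi iy})\bigr).
\]
Then $w$ is uniform. Given $w$, the point $e^{2\pi iy}$ is uniform on an orbit, so $\xi$ has conditional density
\begin{equation}\label{eq:pw}
p_w(\xi)=(1\pm n^{-2})\nu(\xi)\pm e^{-5n}.
\end{equation}
Its distribution function $F_w(\xi)$ is the average of $\min\{1,(\xi-g(e^{2\pi iy}))_+\}$ over the preimages $y$ of $w$. Hence $F$ is Lipschitz in $(w,\xi)$, with gradient at most $Cp_w(\xi)$ almost everywhere.

Let $t$ be the $F_w(\xi)$-quantile of the even extension of $\sI_n$. Then $(w,|t|)$ has the required law. The gradient of $t$ is at most $Cp_w(\xi)/\mathcal I(F_w(\xi))$, so it remains to bound this ratio.

If $\nu(\xi)\le e^{-2n}$, the ratio is bounded because $\mathcal I\ge e^{-2n}$. Otherwise $|\xi|\le3\sqrt n$, and both tails of $\nu$ at $\xi$ have mass at least $e^{-3n}$. Integrating \eqref{eq:pw} over $[-n,\xi]$ and $[\xi,n]$ shows that each tail of $p_w$ is at least half the corresponding tail of $\nu$. Concavity and symmetry give $\mathcal I(F_w(\xi))\ge\mathcal I(F_\nu(\xi))/2\ge\nu(\xi)/4$, and the ratio is again bounded.

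\medskip\noindent\textbf{Part (ii), Step 1: two rounds of translation.}
Write $m=n-1=m_1+m_2$, with $m_1$ even and $|m_i-n/2|\le2$. By \eqref{eq:elementary}, we may start from $(x,y,t)\in\sQ^{m_1}\times\sT^{m_2}\times\sI_n$. We choose a large universal $H$ and then a large $K$, and put $\eta=e^{-Hn}$. Constants without a subscript do not depend on $H$ or $K$.

Fix a smooth diffeomorphism $\tau$ of $\C$ that preserves $\gamma$, is the identity outside a compact set, and has $\tau(0)\ne0$. A short-time flow of $\gamma^{-1}\nabla^\perp h$ will do, where $h$ is compactly supported and $\nabla h(0)\ne0$. Let $W(re^{i\varphi})=re^{iK\varphi}$. Let $\Phi$ act on $\R^{m_1}=\C^{m_1/2}$ by $W\circ\tau\circ W$ in each coordinate.

The map $\Phi$ is $C_H$-Lipschitz. It pushes a density $h\gamma$ to $(\avg_{\Phi^{-1}(\cdot)}h)\,\gamma$. Off a finite union of affine subspaces of codimension two, it has $K^{m_1}$ local inverse branches, each of which is $C$-Lipschitz.

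Let $X$ lie off these subspaces, and choose a uniform preimage $x'$ by inverting $W$, $\tau$ and $W$ in turn. The complex coordinates of $x'$ are independent. Each has modulus below $1/K$ with probability at most $C/K$, because $\tau(\{|z|<1/K\})$ subtends an angle at most $C/K$ at the origin. Put $e(x')_i=x'_i/\max(|x'_i|,1/K)$. For large $K$, we have $e(x')\in\mathcal Y_{m_1/2}$ except with probability $\eta$. The last inversion makes $e(x')$ uniform on its orbit.

Theorem~\ref{thm:orbit} now supplies two $C_H$-Lipschitz maps, both bounded by $10\sqrt{Hn}$. The first, $g_1:\sT^{m_2}\to\R^{m_1}$, is a function of $e^{2\pi iy}$ and satisfies \eqref{eq:orbit} on every coset of $K^{-1}\Z^{m_2}$. The second, $g_2:\R^{m_1}\to\R^{m_2}$, is a function of $e(x')$ and satisfies \eqref{eq:orbit} on every such fiber $\Phi^{-1}(X)$, with additive error $2\eta$.

For a parameter $s\in[0,1]$, define
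\[
x'=\Psi\bigl(x+g_1(y)+n\eta s\one\bigr),\qquad X=\Phi(x'),\qquad Y=\Psi\bigl(\tent(Ky)+g_2(x')+\eta s\one\bigr).
\]
The point $z=(X,Y)\in\R^m$ is a $C_H$-Lipschitz function of $(x,y)$, and $|z|\le r_*:=C\sqrt{Hn}$.

\medskip\noindent\textbf{Step 2: the density of $z$.}
The preimages of $b\in\sQ^{m_2}$ under $y\mapsto\tent(Ky)$ are $y_{j,\epsilon}(b)=(j+\epsilon b/2)/K$, where $j\in\{0,\dots,K-1\}^{m_2}$ and $\epsilon\in\{\pm1\}^{m_2}$. We use this formula for all $b\in\R^{m_2}$. For fixed $s$, the density of $z$ is
\begin{equation}\label{eq:fs}
f_s(z)=\avg_{x'\in\Phi^{-1}(X)}\ w\,1_{\sQ^{m_2}}(b)\,\avg_{j,\epsilon}1_{\sQ^{m_1}}(a),
\end{equation}
where
\[
w=\mathcal J(x')\mathcal J(Y)\frac{\gamma(X)}{\gamma(x')},\qquad
b=\Psi^{-1}Y-g_2(x')-\eta s\one,\qquad
a=\Psi^{-1}x'-g_1(y_{j,\epsilon}(b))-n\eta s\one .
\]
Since $W$ preserves moduli and $\tau$ is fixed, \eqref{eq:Psi} gives $w\le C^n$. It also gives $|\nabla_zw|\le C^n$ along each branch when $|z|\le r_*+1$.

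By \eqref{eq:orbit} and \eqref{eq:Psi}, the inner average in \eqref{eq:fs} is $(1\pm n^{-2})\gamma(x')/\mathcal J(x')\pm n^2\eta$. Likewise, the average of $1_{\sQ^{m_2}}(b)$ over $x'$ is $(1\pm n^{-2})\gamma(Y)/\mathcal J(Y)\pm n^2\eta$. Hence
\begin{equation}\label{eq:near}
f_s(z)=(1\pm3n^{-2})\gamma(z)\pm C^n\eta .
\end{equation}

We next show that
\begin{equation}\label{eq:prim}
z\longmapsto\int_0^sf_{s'}(z)\,ds'\quad\text{has a }C^n\text{-Lipschitz version.}
\end{equation}
Fix a local branch $x'$ and a pair $(j,\epsilon)$, and let the parameter range over $\R$. Each coordinate of $b$ decreases in the parameter at rate $\eta$. The term $g_1(y_{j,\epsilon}(b))$ changes at rate at most $C_H\sqrt n\,\eta$, so each coordinate of $a$ decreases at a rate between $n\eta/2$ and $2n\eta$. Both $a$ and $b$ are $C_H$-Lipschitz in $z$.

It follows that $(a,b)\in\sQ^m$ exactly when the parameter lies in $[s_-,s_+]$. Here $s_-$ is the last time at which a coordinate crosses $1$, and $s_+$ is the first time at which a coordinate crosses $0$. Both are $(C_H/\eta)$-Lipschitz in $z$. This term contributes $w\,(\min(s_+,s)-\max(s_-,0))_+$ to the integral in \eqref{eq:prim}.

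At almost every $z$, the factor after $w$ has zero gradient unless $(a,b)\in\partial\sQ^m$ for some parameter in $[0,1]$. In that case, at parameter $0$, the point $(a,b)$ lies within $\ell_\infty$ distance $2n\eta$ of one of the $2m$ facets. Each such neighborhood confines either $a$ or $b$ to a box of width $4n\eta$ in one direction. By the estimates \eqref{eq:orbit} for $g_1$ and $g_2$, the proportion of triples $(x',j,\epsilon)$ concerned is at most $Cn^2\eta$.

The gradient of the integral is therefore at most $C^n(1+n^2\eta\cdot C_H/\eta)\le C^n$. The exceptional set has codimension two, so almost every segment avoids it. This proves \eqref{eq:prim}.

\medskip\noindent\textbf{Step 3: folding onto the hemisphere.}
Let $\Gamma(r)=\gamma\{|z|\le r\}$ and $r_1=2\sqrt m$. Set
\[
v(r)=\Gamma(r)/\Gamma(r_1)\quad(r\le r_1),\qquad v(r)=1-\tfrac12\bigl(1-e^{-(r-r_1)}\bigr)\quad(r\ge r_1).
\]
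Let $\Theta(z)\in\sS^m_+$ be the point in direction $z/|z|$ from the pole that lies on the boundary of the polar cap of relative measure $v(|z|)$. The second formula sends the exterior of the ball injectively into an interior layer, using the exponential displacement of \citet{koo}.

The map $\Theta$ is $C$-Lipschitz. To see this, let $\mathcal S$ be the profile of the distance to a pole in $\sS^m$, which is concave. The contraction theorem and \eqref{eq:V} give $\Gamma'\le\sqrt6\,\mathcal S(\Gamma)$. The distance from $\Theta(z)$ to the pole has radial derivative $v'/\{2\mathcal S(v/2)\}$. For $r<r_1$, with $\lambda=1/\{2\Gamma(r_1)\}\le1$, this equals $\lambda\Gamma'/\mathcal S(\lambda\Gamma)\le\sqrt6$. For $r>r_1$ it is bounded because $\mathcal S\ge c$ on $[1/4,1/2]$. The distance is thus at most $C|z|$, which bounds the tangential derivatives.

For fixed $s$, the point $\zeta=\Theta(z)$ has density
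\[
\rho_s(\zeta)=\sum_{z\in\Theta^{-1}(\zeta)}f_s(z)\,\frac{\Gamma'(|z|)}{\gamma(z)\,|v'(|z|)|}.
\]
Off the equator there is one inner preimage and at most one outer preimage. On $\{|z|\le r_1\}$ we have $\gamma\ge C^{-n}$, and $\Gamma(r_1)\ge1-e^{-cn}$. By \eqref{eq:near}, the inner term is $1\pm4n^{-2}$ when $H$ is large.

For $r_1\le r\le r_*+1$, the ratio $\Gamma'(r)/\gamma(z)$ is the area of a Euclidean sphere of radius $r$. The outer weight is therefore at most $(CH)^n$. Also $\Gamma'(r)\le e^{-cn}$ in this range. Hence the outer term is at most $4e^{r_*-cn}+(CH)^n\eta$, and for large $H$ we get
\begin{equation}\label{eq:rho}
|\rho_s-1|\le1/n .
\end{equation}

On the inner ball, $\Theta$ is $C$-Lipschitz with Jacobian at least $C^{-n}$, so its inverse is $C^n$-Lipschitz. The outer inverse has derivative at most $C_He^{r_*}$ where $r\le r_*+1$. Both weights have gradient at most $(CH)^n$ in these ranges, and the integral in \eqref{eq:prim} vanishes for $|z|\ge r_*$. Thus $R(\zeta,s)=\int_0^s\rho_{s'}(\zeta)\,ds'$ is $(CH)^n$-Lipschitz in $\zeta$.

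\medskip\noindent\textbf{Step 4: exact correction.}
Let $F$ be the distribution function of $\sI_n$ and put $n_*=\lfloor1/(n^2\eta)\rfloor$. Take $s=s(t)=\dist(n_*F(t),2\Z)$ in the construction above. This divides $\sI_n$ into $n_*$ intervals of equal probability, on each of which $s$ is monotone and uniform on $[0,1]$. The function $s$ is $Cn_*$-Lipschitz, so $(x,y,t)\mapsto(\zeta,t)$ is $C_H$-Lipschitz.

Let $U$ be given by Lemma~\ref{lem:fiber}. Replace $t$ by the point $t'$ of the same interval for which $s(t')=U(\zeta,s(t))$. Endpoints are fixed, so this change is continuous. Each interval has length at most $e^{2n}/n_*$, and the density of $\sI_n$ varies on it by a factor of at most $2$. Hence
\[
|\partial_tt'|\le8,\qquad |\nabla_\zeta t'|\le4(CH)^ne^{2n}/n_*\le1,
\]
provided that $H$ is a large enough universal constant.

Now $t'$ has law $\sI_n$ and is independent of $\zeta$, whose density is $R(\cdot,1)$. By \eqref{eq:rho}, Proposition~\ref{prop:heat}(a) applies to this density and completes part (ii).

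\medskip\noindent\textbf{Part (iii).}
We use unit spheres, since rescaling the source and the target together does not change Lipschitz constants. Write the source point as $(y,\alpha)$ with $\alpha=t/\sqrt n$. Let $F(\alpha)$ be $\int_0^\alpha\cos^{n-1}$, normalized so that $F(\pi/2)=1$. For $y_0\in[0,1]$, let $a(y_0)\in[\pi/6,6/5]$ solve $\sin a-y_0\cos a=1/2$. This is a smooth function that does not depend on $n$. Define $\alpha'$ by
\[
F(\alpha')=F(\alpha)\,F(a(y_0))/F(6/5).
\]
Then $\alpha'\le\min(\alpha,a)$. Since $F'$ is decreasing, the derivatives of $\alpha'$ in $\alpha$ and in $a$ are at most $1$.

The point $x=(y\cos\alpha',\sin\alpha')$ is thus a $C$-Lipschitz function of $(y,\alpha)$. It is distributed on $\Omega=\{x_0\ge0,\ 0\le x_n\le x_0+1/2\}$, with density proportional to $1/F(a(y_0))$. In polar coordinates $(x_0,x_n)=(r\cos\varphi,r\sin\varphi)$,
\[
\Omega=\{0\le\varphi\le\varphi_*(r)\},\qquad \varphi_*(r)=\frac\pi4+\arcsin\frac{\min\{1,1/(2r)\}}{\sqrt2}.
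\]
The function $\varphi_*$ is Lipschitz, with values in $[\pi/4,\pi/2]$. The substitution $\varphi\mapsto\pi\varphi/\varphi_*(r)$ therefore maps $\Omega$ onto the hemisphere $\{x_n\ge0\}$, and both it and its inverse have derivative at most $C$.

The resulting density is proportional to $\varphi_*(r)/F(a(y_0))$. For $a\ge\pi/6$ we have $F(a)\in[1/2,1]$ and $F'(a)\le C$. Also, $y_0=x_0/\cos\alpha'$ has bounded derivative on $\Omega$. Proposition~\ref{prop:heat}(b) thus applies with a universal $A$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:down}}\label{pf:down}

\begin{proof}
\textbf{Part (i).}
Rescale and fold onto the half-ball $\{|x|\le1,\ x_0\ge0\}$, and let $e$ be the unit vector of the coordinate $x_0$. We define a point $p(x)$ of the unit hemisphere. For $|x|\ge1/2$, let $p=x/|x|$. For $|x|\le1/2$, put $w=2x+e$ and define
\[
\lambda=\frac{|w|^2}{2\,w\cdot e},\qquad p=\frac w\lambda-e .
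\]
The two definitions agree when $|x|=1/2$. The map $p$ is $C$-Lipschitz because $w\cdot e\ge1$.

On the inner half-ball, $\lambda$ ranges over $[1/(1+p_0),1]$, and $dx=2^{-n}\lambda^{n-1}(1+p_0)\,d\lambda\,dp$. Hence $p$ has density
\[
\rho(p)=1+2^{-n}\{p_0-(1+p_0)^{1-n}\}.
\]
The conditional distribution function along a fiber of $p$ is
\[
U=\frac{2^{-n}\{(1+p_0)\lambda^n-(1+p_0)^{1-n}\}}{\rho(p)}\quad(|x|\le\tfrac12),\qquad
U=\frac{|x|^n+\rho(p)-1}{\rho(p)}\quad(|x|\ge\tfrac12).
\]
It is $Cn$-Lipschitz, uniform on $[0,1]$, and independent of $p$. On $\sB^n$, the map $(\sqrt m\,p,U/n)$ is therefore $C$-Lipschitz. Proposition~\ref{prop:heat}(a) and \eqref{eq:elementary} complete part (i).

\medskip\noindent\textbf{Part (ii), Step 1: spreading the sphere.}
Let $\delta>0$ be a small constant and put $r_0=(\pi-\delta)\sqrt m$. Let $\widetilde V$ equal the potential $V$ of \eqref{eq:V} for $|z|\le r_0$, and continue it by its second-order Taylor polynomial in $|z|$. Then $\frac16{\rm Id}\le\nabla^2\widetilde V\le C_\delta{\rm Id}$.

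For $|z|\ge r_0$ we have $e^{-\widetilde V(z)}\le\delta^{m-1}e^{-(|z|-r_0)^2/12}$. The mass of $e^{-\widetilde V}/\vol(\sS^m)$ outside $\{|z|\le r_0\}$ is therefore at most $(C\delta)^m$. The same bound holds for the measure of the spherical cap beyond distance $r_0$ from the pole.

By the contraction theorem, the radial map from the normalization of $e^{-\widetilde V}$ to $\gamma$ is $C_\delta$-Lipschitz. It sends $\{|z|\le r_0\}$ onto a ball of radius $r_*\le C_\delta\sqrt m$. This radius satisfies $ce^{-r_*^2}\le\gamma\{|z|>r_*\}\le(C\delta)^m$, so $r_*\ge\sqrt m$ for small $\delta$.

Apply this map, in normal coordinates, to the part of $\sS^m$ within distance $r_0$ of the pole. On the remaining cap, send the point with direction $\theta$ at distance $u$ from the opposite pole to $r_*u\theta/(\delta\sqrt m)$. The two pieces agree on their common boundary, and together they form a $C_\delta$-Lipschitz map $Z:\sS^m\to\R^m$. Its image density is
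\begin{equation}\label{eq:spread}
f=(\kappa\gamma+q)1_{\{|z|\le r_*\}},\qquad |\kappa-1|\le(C\delta)^m,\qquad
q(z)=\Bigl(\frac{\delta\sqrt m}{r_*}\Bigr)^m\frac{e^{-V(\delta\sqrt m\,z/r_*)}}{\vol(\sS^m)} .
\end{equation}

\medskip\noindent\textbf{Step 2: wrapping.}
For $t\in[0,1/n]$ put $s=nt$, and consider $(1+sn^{-4})Z$ modulo $\Z^m$. This is a $C_\delta$-Lipschitz map on $\sS^m\times[0,1/n]$. Let $f_s$ be the density of $(1+sn^{-4})Z$, and let $\vartheta(z)=\sum_{j\in\Z^m}\gamma(z+j)$. The function $\vartheta$ is a product of copies of one smooth positive density on the circle, so $\vartheta\ge c^m$.

The Gaussian part of $f_s$ is $(1\pm n^{-2})\gamma$ on its support, which contains $\{|z|\le r_*\}$. The terms of $\vartheta$ with $|z+j|>r_*$ sum to at most $C^me^{-r_*^2/4}\le(C\delta^{1/4})^m$. A ball of radius $2r_*$ contains at most $(Cr_*/\sqrt m)^m$ lattice points, so $q$ contributes at most $(C\delta)^m$ to the periodization. For a small universal $\delta$, it follows that
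\[
\sum_{j\in\Z^m}f_s(z+j)=(1\pm1/n)\,\vartheta(z).
\]
Apply to each coordinate the circle diffeomorphism that makes the factor of $\vartheta$ uniform. The resulting point $\zeta\in\sT^m$ has conditional density $\rho_s=1\pm1/n$.

The function $\int_0^sf_{s'}(z)\,ds'$ is the integral, over the range $s'\ge n^4(|z|/r_*-1)$, of a bounded function with bounded gradient. It is therefore $Cn^4$-Lipschitz, and it vanishes for $|z|\ge2r_*$. After periodization and division by $\vartheta$, the hypothesis of Lemma~\ref{lem:fiber} holds with $\Lambda=C^m$. For a large universal integer $k$, the map $(\zeta,k^{-m}U)$ is then $C$-Lipschitz. Proposition~\ref{prop:heat}(a), applied to $\zeta$, completes part (ii).

\medskip\noindent\textbf{Part (iii).}
The map
\[
(y,t)\longmapsto\Bigl(ky,\ t+\sum_{i=1}^mk^{1-i}y_i\Bigr)\bmod\Z^n
\]
is $(k+3)$-Lipschitz on $\sQ^m\times[0,k^{-m}]$. Write $ky_i=j_i+w_i$ with $j_i\in\Z$ and $w_i\in[0,1)$. The digits $j_i$ are independent, uniform on $\{0,\dots,k-1\}$, and independent of $w$. Hence $t+\sum_ik^{-i}j_i$ is uniform on $[0,1]$ and independent of $w$. The last coordinate of the image is thus uniform on the circle given the others.
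\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{pf:main}

\begin{proof}
We first verify the last relation in \eqref{eq:elementary}, at unit scale. Let $F(\varphi)$ be the relative measure of the polar cap of angle $\varphi$ in the hemisphere. Send polar angle $\varphi$ to radius $r=F(\varphi)^{1/n}$, keeping the direction. This map preserves measure. The identity
\[
\int_0^\varphi\sin^{n-1}t\,dt=\sin^n\varphi\int_0^1\frac{u^{n-1}\,du}{\sqrt{1-u^2\sin^2\varphi}}
\]
shows that $F/\sin^n$ is increasing and that $F'/F\le n/\sin\varphi$. Hence $r\le\sin\varphi$ and $r'=rF'/(nF)\le1$, so the map is $1$-Lipschitz.

For large $n$, Propositions~\ref{prop:up} and~\ref{prop:down} together with \eqref{eq:elementary} give
\[
\sQ^n\succeq\sS^n_+\succeq\sS^n\succeq\sB^n\succeq\sT^n\succeq\sQ^n .
\]
Finitely many dimensions remain. In each of them the radial map above is bi-Lipschitz, and there is a measure-preserving bi-Lipschitz homeomorphism between $\sB^n$ and $\sQ^n$ \citep{ghkr}. Enlarging the constant covers these cases. Every map obtained is onto, because its image is compact and has full measure.
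\end{proof}

\subsection{Proof of Corollary~\ref{cor:gauss}}

\begin{proof}
By the contraction theorem it suffices to treat $\mu=\gamma$. Compose the map $\sQ^n\to\sS^n$ of Theorem~\ref{thm:main} with the map $Z$ of Section~\ref{pf:down}, taken with $m=n$. By \eqref{eq:spread}, the total variation error is at most $(C\delta)^n$. This is at most $e^{-An}$ for a suitable $\delta=\delta(A)$. In the finitely many dimensions that are too small for this argument, use the quantile function of a truncated Gaussian in each coordinate.

Conversely, an $L$-Lipschitz image of $\sQ^n$ lies in a slab of width $L\sqrt n$. The complement of such a slab has Gaussian measure at least $ce^{-L^2n}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:poly}}\label{pf:poly}

\begin{proof}
Use polar coordinates centered at a maximum point of $F$. Then $\avg F$ is an average of integrals $\ell\int_0^1f(t)t^{\ell-1}\,dt$, where each $f$ is a polynomial of degree at most $\Delta$, is nonnegative on $[0,1]$, and has $f(0)=\max F$.

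Put $\sqrt a=\ell/\{2(\ell+\Delta)\}\le1/2$. Chebyshev's extremal inequality gives
\[
f(0)\le\Bigl(\frac{1+\sqrt a}{1-\sqrt a}\Bigr)^{\Delta}\max_{[a,1]}f\le e^{2\ell}\max_{[a,1]}f .
\]
Markov's inequality $|f'|\le C\Delta^2\max_{[a,1]}f$ on $[a,1]$ gives $\int_a^1f\ge c(1+\Delta)^{-2}\max_{[a,1]}f$. Therefore
\[
\int_0^1f(t)t^{\ell-1}\,dt\ge c\,a^\ell e^{-2\ell}(1+\Delta)^{-2}f(0).
\]
Since $(1+\Delta)^2\le4^\ell(1+\Delta/\ell)^\ell$, the lemma follows.
\end{proof}

\begin{thebibliography}{}

\bibitem[Bakry et~al., 2014]{bgl}
Bakry, D., Gentil, I., and Ledoux, M. (2014). \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer.

\bibitem[Beltr\'an et~al., 2023]{beltran}
Beltr\'an, C., Ferizovi\'c, D., and L\'opez-G\'omez, P.~R. (2023). Measure-preserving mappings from the unit cube to some symmetric spaces. arXiv:2303.00405.

\bibitem[Benjamini et~al., 2016]{bcs}
Benjamini, I., Cohen, G., and Shinkar, I. (2016). Bi-Lipschitz bijection between the Boolean cube and the Hamming ball. \emph{Israel J. Math.}, 212.

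\bibitem[Burago and Kleiner, 1998]{burago}
Burago, D. and Kleiner, B. (1998). Separated nets in Euclidean space and Jacobians of biLipschitz maps. \emph{Geom. Funct. Anal.}, 8.

\bibitem[Caffarelli, 2000]{caffarelli}
Caffarelli, L.~A. (2000). Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.}, 214.

\bibitem[Cheng et~al., 2026]{cheng}
Cheng, L., Cheng, Q., and Wang, Y. (2026). On Property (H) of $c_0$ and Lipschitz problems of Gromov and Johnson. arXiv:2609.15817.

\bibitem[Dinh et~al., 2014]{dinh}
Dinh, L., Krueger, D., and Bengio, Y. (2014). NICE: Non-linear independent components estimation. arXiv:1410.8516.

\bibitem[Eldan and Klartag, 2008]{eldan}
Eldan, R. and Klartag, B. (2008). Pointwise estimates for marginals of convex bodies. \emph{J. Funct. Anal.}, 254.

\bibitem[Fathi et~al., 2024]{fathi}
Fathi, M., Mikulincer, D., and Shenfeld, Y. (2024). Transportation onto log-Lipschitz perturbations. \emph{Calc. Var. Partial Differential Equations}, 63.

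\bibitem[Fonseca and Parry, 1992]{fonseca}
Fonseca, I. and Parry, G. (1992). Equilibrium configurations of defective crystals. \emph{Arch. Rational Mech. Anal.}, 120.

\bibitem[Griepentrog et~al., 2008]{ghkr}
Griepentrog, J.~A., H\"oppner, W., Kaiser, H.-C., and Rehberg, J. (2008). A bi-Lipschitz continuous, volume preserving map from the unit ball onto a cube. \emph{Note Mat.}, 28.

\bibitem[Gromov, 1999]{gromov}
Gromov, M. (1999). \emph{Metric Structures for Riemannian and Non-Riemannian Spaces}. Birkh\"auser.

\bibitem[Janson, 1997]{janson}
Janson, S. (1997). \emph{Gaussian Hilbert Spaces}. Cambridge University Press.

\bibitem[Kim and Milman, 2012]{kim}
Kim, Y.-H. and Milman, E. (2012). A generalization of Caffarelli's contraction theorem via (reverse) heat flow. \emph{Math. Ann.}, 354.

\bibitem[Knothe, 1957]{knothe}
Knothe, H. (1957). Contributions to the theory of convex bodies. \emph{Michigan Math. J.}, 4.

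\bibitem[Kolesnikov, 2011]{kolesnikov}
Kolesnikov, A.~V. (2011). Mass transportation and contractions. arXiv:1103.1479.

\bibitem[Koo et~al., 2026]{koo}
Koo, T., Stuart, E.~A., Rudolph, K.~E., and Miles, C.~H. (2026). Causal effects of modified treatment policies under positivity violations: Partial identification and inference. arXiv:2608.23971.

\bibitem[Lata{\l}a and Wojtaszczyk, 2008]{latala}
Lata{\l}a, R. and Wojtaszczyk, J.~O. (2008). On the infimum convolution inequality. \emph{Studia Math.}, 189.

\bibitem[Lovett and Viola, 2012]{lovett}
Lovett, S. and Viola, E. (2012). Bounded-depth circuits cannot sample good codes. \emph{Comput. Complexity}, 21.

\bibitem[McMullen, 1998]{mcmullen}
McMullen, C.~T. (1998). Lipschitz maps and nets in Euclidean space. \emph{Geom. Funct. Anal.}, 8.

\bibitem[Mikulincer, 2020]{mikulincer}
Mikulincer, D. (2020). A CLT in Stein's distance for generalized Wishart matrices and higher order tensors. arXiv:2002.10846.

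\bibitem[Moser, 1965]{moser}
Moser, J. (1965). On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.}, 120.

\bibitem[Rivi\`ere and Ye, 1996]{riviere}
Rivi\`ere, T. and Ye, D. (1996). Resolutions of the prescribed volume form equation. \emph{NoDEA Nonlinear Differential Equations Appl.}, 3.

\bibitem[Rosenblatt, 1952]{rosenblatt}
Rosenblatt, M. (1952). Remarks on a multivariate transformation. \emph{Ann. Math. Statist.}, 23.

\end{thebibliography}
\end{document}
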